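\documentclass[a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\usepackage{fullpage}

\newcommand{\wt}{\widetilde}
\newcommand{\ov}{\overline}
\newcommand{\bs}{\backslash}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\CN}{\mathcal{N}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\CS}{\mathcal{S}}
\newcommand{\CU}{\mathcal{U}}
\newcommand{\CV}{\mathcal{V}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\Exp}{\mathrm{Exp}}
\newcommand{\Ind}{\mathrm{Ind}}
\newcommand{\Wh}{\mathrm{Wh}}
\newcommand{\Vol}{\mathrm{Vol}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\diag}{\mathrm{diag}}

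\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}

\begin{document}

\title{Local Coefficient Matrices and Highly Ramified Twists}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\wt G$ be an $n$-fold central extension of a quasi-split reductive group $G$ over a $p$-adic field. We solve the stability problem for the Langlands--Shahidi local coefficient matrices of $\wt G$. After a highly ramified twist, such a matrix equals a local coefficient of the linear group $G$ times the action of one explicit group element on the Whittaker functionals. Consequently, stability in its classical form holds for the $n$th power of the matrix, and can fail for the matrix itself even when Whittaker models are unique. We also show that highly ramified Plancherel measures depend neither on the representation nor on the cover.
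\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsubsection{Local coefficient matrices}
Let $G$ be a quasi-split connected reductive group over a finite extension $F$ of $\mathbb{Q}_p$, and let
\[1\longrightarrow\mu\longrightarrow\wt G\longrightarrow G\longrightarrow 1\]
be a topological central extension by a finite group $\mu$ of order $n$. The covers of Brylinski--Deligne \cite{BD01} are the main examples. Fix a Borel subgroup $B=TU$ and a generic character $\psi$ of $U$. Let $P=MN$ be a standard parabolic subgroup with opposite $\ov P=M\ov N$. For a smooth representation $\sigma$ of $\wt M$ of finite length, denote by $\Wh(\sigma)$ its space of $\psi$-Whittaker functionals.

The Whittaker functionals on the representations induced from $\sigma$ through $P$ and through $\ov P$ are both parametrized by $\Wh(\sigma)$. The standard intertwining operator between these two representations therefore defines an endomorphism
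\[\CC(\sigma)\colon \Wh(\sigma)\longrightarrow\Wh(\sigma)\]
(see Definition \ref{defn-C}). If $n=1$ and $\sigma$ is irreducible and generic, then $\Wh(\sigma)$ is a line and $\CC(\sigma)$ is the reciprocal of Shahidi's local coefficient \cite{Sha81}. This scalar is the source of the Langlands--Shahidi $\gamma$-factors \cite{Sha90}.

For $n>1$ the space $\Wh(\sigma)$ usually has larger dimension. This is the main obstacle to a Langlands--Shahidi method for covers \cite{Gao18}. The endomorphism $\CC(\sigma)$ is then called the local coefficient matrix. For principal series it goes back to Kazhdan--Patterson \cite{KP84}, and its entries and invariants were studied by Szpruch \cite{Szp19} and Gao--Shahidi--Szpruch \cite{GSS23,GSS21}. For a general $\sigma$, even the dimension of $\Wh(\sigma)$ is poorly understood.

\subsubsection{The stability problem}
Fix a rational character $\nu$ of $M$ such that $k_\beta=\langle\nu,\beta^\vee\rangle$ is positive for every absolute root $\beta$ of $N$. For a character $\chi$ of $F^\times$, write $\sigma_\chi=\sigma\otimes(\chi\circ\nu)$. The stability problem is to describe how $\CC(\sigma_\chi)$ depends on $\sigma$ when the conductor of $\chi$ is large.

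For linear groups, the answer expected by Shahidi \cite{Sha02} is that only the central character of $\sigma$ matters. The models are Deligne's theorem on Artin $\varepsilon$-factors \cite{Del73} and the lemma of Jacquet--Shalika \cite{JS85}. Many pairs $(G,M)$ have been treated through the asymptotics of partial Bessel functions. We mention Cogdell--Piatetski-Shapiro--Shahidi \cite{CPSS08}, Cogdell--Shahidi--Tsai \cite{CST17} for the exterior and symmetric squares, and Deng--She \cite{DS26} for the exterior cube of $\GL_6$. In positive characteristic there is a global proof by Gan--Lomel\'i \cite{GL18}.

For nonlinear covers, Zhang \cite{Zha17} proved stability for Rankin--Selberg $\gamma$-factors of the double cover of $\Sp_{2r}$, where Whittaker models are unique. To our knowledge, no stability result for the matrices has appeared beyond what can be read from the principal series computations above.

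Fix a nontrivial additive character $\psi_F$ of $F$. A \emph{parameter} of $\chi$ is an element $b\in F$ such that
\begin{equation}\label{eq-b}
\chi(\exp x)=\psi_F(bx),\qquad x\in p^2\CO,
\end{equation}
where $\CO$ is the ring of integers. Parameters always exist, and $|b|$ tends to infinity with the conductor of $\chi$.

\begin{example}\label{ex-SL2}
Take $G=\SL_2$ and $M=T$. Put $u(x)=\left(\begin{smallmatrix}1&x\\0&1\end{smallmatrix}\right)$ and $\psi(u(x))=\psi_F(x)$, and let $\wt w$ be a lift of $\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$. For $x\neq0$ we have $u(-1/x)\,\wt w\,u(-x)\in\wt z_x\ov U$ for a unique lift $\wt z_x$ of $\diag(x^{-1},x)$. Substituting this in the intertwining integral gives
\[\CC(\sigma)\lambda=\int_{F^\times}\lambda\circ\sigma(\wt z_x)\,\psi_F(x)\frac{dx}{|x|},\]
understood as a principal value. For a character $\xi$ of the linear torus, this is Tate's factor $\gamma(1,\xi,\psi_F)$. After a highly ramified twist, only the points $x$ close to $b$ contribute, so that
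\[\CC(\sigma_\chi)\lambda=\gamma(1,\chi,\psi_F)\cdot\lambda\circ\sigma(\wt z_b).\]
\end{example}

\subsubsection{Main Results}
We prove that the last formula persists for all groups, covers and representations. In Section \ref{sec-central} we attach to each $b\in F^\times$ an element $\wt z_b$ of the preimage $\wt Z_M$ of the center of $M$. Let $\sigma^0$ be the principal series of the linear group $M$ induced from the trivial character of $T$, and put
\[c(\chi)=\CC(\sigma^0_\chi).\]
This scalar does not depend on the cover.

\begin{thm}[Theorem \ref{thm-main} and Proposition \ref{prop-split}]\label{intro-main}
Let $\sigma$ be a smooth representation of $\wt M$ of finite length. If the conductor of $\chi$ is large enough and $b$ is a parameter of $\chi$, then $c(\chi)\neq0$ and
\[\CC(\sigma_\chi)\lambda=c(\chi)\cdot\lambda\circ\sigma(\wt z_b),\qquad\lambda\in\Wh(\sigma).\]
If $G$ is split and the normalizations are those of Section \ref{sec-explicit}, then
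\[c(\chi)=\prod_\beta\gamma(1,\chi^{k_\beta},\psi_F),\]
and $\wt z_b$ lies above $\prod_\beta\beta^\vee(k_\beta b)^{-1}$. Both products run over the roots of $N$.
\end{thm}

There is no condition on $p$; in particular $p$ may divide $n$. The group $\wt Z_M$ need not be central in $\wt M$, and this affects the form that stability takes.

\begin{cor}[Corollary \ref{cor-stable} and Proposition \ref{prop-counter}]
Let $\sigma_1,\sigma_2$ be irreducible generic representations of $\wt M$, and let $\chi$ be sufficiently ramified.
\begin{enumerate}
\item If $\Wh(\sigma_1)\cong\Wh(\sigma_2)$ as $\wt Z_M$-modules, then $\CC(\sigma_{1,\chi})$ and $\CC(\sigma_{2,\chi})$ are conjugate.
\item If $\sigma_1$ and $\sigma_2$ have the same central character, then $\CC(\sigma_{1,\chi})^n$ and $\CC(\sigma_{2,\chi})^n$ are the same scalar. The exponent $n$ can be dropped when $\wt Z_M$ is central in $\wt M$.
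\item The exponent cannot be dropped for the double cover of $\SL_3$, even if $\dim\Wh(\sigma_i)=1$.
\end{enumerate}
\end{cor}

For $n=1$, part (2) is the stability of Shahidi's local coefficients. The same method applies to Harish-Chandra's $j$-function, whose reciprocal is the Plancherel measure up to a constant. Here $\sigma$ need not be generic.

\begin{thm}[Theorem \ref{thm-plancherel}]
Let $\sigma$ be an irreducible smooth representation of $\wt M$. If $\chi$ is sufficiently ramified, then $j(\sigma_\chi)$ equals the $j$-function of the linear group $G$ at the character $\chi\circ\nu$.
\end{thm}

\subsubsection{The localization}
We do not use Bessel functions or uniqueness of models. Instead we follow one vector through the intertwining operator. Represent $\psi$ by a regular nilpotent element $f$ of the Lie algebra, and $d\nu$ by a central element $H$ of $\fm$. The element $Y_b=f+bH$ defines a character of a suitable compact open subgroup, and our vector is an eigenvector for this character. Its image is again an eigenvector. We show that every such eigenvector is supported near a single point of $P\bs G$ (Proposition \ref{prop-support}).

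The subgroups are those of Rodier \cite{Rod75} and M\oe glin--Waldspurger \cite{MW87}, and the vectors are twisted forms of the Howe vectors used by Baruch \cite{Bar95}. The support estimate rests on an intertwining argument of Howe \cite{How74}. Computing with vectors localized at a point of the Lie algebra is the viewpoint of Nelson--Venkatesh \cite{NV21}. Sections of small support coming from types were used to compute local coefficients of general linear groups in \cite{JK21}.

\subsubsection{The central element}
The point of $P\bs G$ just mentioned lies in the big cell. By a theorem of Kostant, its torus coordinate is central in $M$ (Proposition \ref{prop-z}). Unipotent elements lift canonically to $\wt G$, so this coordinate has a canonical lift $\wt z_b$. Near the point, the integrand sees $\sigma$ only through $\sigma(\wt z_b)$, and no cocycle appears. What remains is one oscillatory integral common to all representations of $\wt M$, genuine or not. We identify it by taking $\sigma=\sigma^0$.

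\subsubsection{Further questions}
Our lower bound for the conductor comes from a compactness argument and is not explicit. The proof uses the exponential map, so it does not cover fields of positive characteristic. We also do not determine $\det\CC(\sigma_\chi)$ for $\chi$ of small conductor, which is what a theory of $\gamma$-factors along the lines of \cite{GSS23} would need.

\section{Local coefficient matrices}

This section contains the definition of $\CC(\sigma)$ and the compact subgroups used to compute it.

\subsection{Notation}

\subsubsection{}
Let $\varpi$ be a uniformizer of $F$. Algebraic groups are identified with their $F$-points, and Lie algebras are denoted by gothic letters. Roots are relative roots unless they are called absolute. Let $\ov B=T\ov U$ be opposite to $B$. Put $U_M=U\cap M$, and define $\ov U_M$, $B_M$, $\ov B_M$ in the same way. Let $Z_M$ be the center of $M$ and $\CN_M$ the nilpotent cone of $\fm$. For $X\in\fg$, write $X=X_{\ov\fn}+X_\fm+X_\fn$.

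Fix a nondegenerate invariant symmetric form $\langle\cdot,\cdot\rangle$ on $\fg$. There is a unique $f$ in the sum of the spaces $\fg_{-\alpha}$, $\alpha$ simple, such that
\[\psi(\exp Z)=\psi_F(\langle f,Z\rangle),\qquad Z\in\fu.\]
Since $\psi$ is generic, $f$ has a nonzero component in each of these spaces, and $f_\fm$ is a regular nilpotent element of $\fm$.

Define $H$ in the center of $\fm$ by $\langle H,Z\rangle=d\nu(Z)$ for $Z\in\fm$. As $k_\beta\neq0$, we have $\beta(H)\neq0$ for each absolute root $\beta$ of $N$. Hence the centralizer of $H$ in $G$ is $M$.

Let $d$ be the sum of the positive absolute coroots, and let $\zeta$ be the sum of the absolute coroots of $N$. Both are cocharacters defined over $F$, and $\zeta$ takes values in $Z_M$. On a root space of height $i$, the operator $\Ad(d(s))$ is multiplication by $s^{2i}$.

\subsubsection{}
Let $P'=M'N'$ be the standard parabolic subgroup conjugate to $\ov P$. Fix $w\in N_G(T)$ such that
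\begin{equation}\label{eq-w}
wP'w^{-1}=\ov P,\qquad wU_{M'}w^{-1}=U_M,\qquad \psi(w^{-1}yw)=\psi(y)\quad(y\in U_M).
\end{equation}
The Tits representative attached to a pinning that defines $\psi$ has these properties \cite[Proposition 9.3.5]{Spr98}. The last condition says that $\Ad(w)f_{\fm'}=f_\fm$. Fix a lift $\wt w\in\wt G$ of $w$.

\subsubsection{}
Choose a faithful representation of $G$. Suppose that all eigenvalues of $Z\in\fg$ in it have absolute value at most $|np^2|$. Define $\Exp(Z)\in\wt G$ as the $n$th power of any lift of $\exp(Z/n)$. This does not depend on the lift. Therefore
\begin{equation}\label{eq-Exp}
g\,\Exp(Z)\,g^{-1}=\Exp(\Ad(g)Z),\qquad g\in\wt G.
\end{equation}
The cover splits over a compact open subgroup, and any such splitting sends $\exp Z$ to $\Exp(Z)$ for small $Z$.

The cover also splits over the unipotent radical of each parabolic subgroup \cite[Appendix I]{MW95}, necessarily by $\exp Z\mapsto\Exp(Z)$. In this way we regard $U$, $\ov U$ and their subgroups as subgroups of $\wt G$. The product maps from $U\times\wt T\times\ov U$ and from $N\times\wt M\times\ov N$ to $\wt G$ are open embeddings.

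\subsection{The definition}

\begin{lem}\label{lem-open}
Let $Q$ be $P$ or $\ov P$, and let $\omega\in N_G(T)$. If $\omega$ sends no simple root to a root of the unipotent radical of $Q$, then $Q\omega U$ is the open double coset. This double coset is $PwN'$ for $Q=P$ and $\ov PN$ for $Q=\ov P$.
\end{lem}
\begin{proof}
The roots of the parabolic subgroup opposite to $Q$ are cut out by a linear inequality. The images of the simple roots satisfy it, hence so do the images of all positive roots. Thus $\omega B\omega^{-1}$ is a Borel subgroup of the opposite parabolic subgroup, and $Q\omega U$ is open. The last assertion follows from \eqref{eq-w}.
\end{proof}

Let $(\sigma,V)$ be a smooth representation of $\wt M$ of finite length. We do not assume that it is genuine, so representations of $M$ are allowed. Put $\Wh(\sigma)=\mathrm{Hom}_{U_M}(\sigma,\psi)$. This space is finite-dimensional, by \cite{Pat15} and the exactness of the twisted Jacquet functor. It does not change when $\sigma$ is twisted by a character of $M$. By \eqref{eq-Exp}, $\wt Z_M$ commutes with $U_M$ and so acts on $\Wh(\sigma)$; this action is studied in \cite{GHPS79,GSS21}.

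Denote by $I(\sigma)$ and $\ov I(\sigma)$ the representations of $\wt G$ obtained by normalized induction through $P$ and $\ov P$. We describe supports of sections by their images in $G$. The next lemma is Rodier's heredity theorem (see \cite{CS80,Ban98}). We recall the argument, since our covers are arbitrary.

\begin{lem}
For $\lambda\in\Wh(\sigma)$, the integrals
\[\ov\Lambda_\lambda(\varphi)=\int_N\lambda(\varphi(x))\psi(x)^{-1}dx,\qquad
\Lambda_\lambda(\varphi)=\int_{N'}\lambda(\varphi(\wt wx'))\psi(x')^{-1}dx',\]
defined on sections supported in the open double coset, extend uniquely to $\psi$-Whittaker functionals on $\ov I(\sigma)$ and $I(\sigma)$. Every Whittaker functional arises from exactly one $\lambda$.
\end{lem}
\begin{proof}
Filter the induced representation by the double cosets $Q\omega U$. The $(U,\psi)$-coinvariants of the piece indexed by $\omega$ are the $(U\cap\omega^{-1}Q\omega,\psi)$-coinvariants of $V$. If the double coset is not open, Lemma \ref{lem-open} gives a simple root subgroup in $U\cap\omega^{-1}Q\omega$ that acts trivially on $V$. These coinvariants then vanish. The open piece gives $V_{U_M,\psi}$, and exactness finishes the proof.
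\end{proof}

Put $\chi_s=\chi|\cdot|^s$. The intertwining operator $A\colon\ov I(\sigma_{\chi_s})\to I(\sigma_{\chi_s})$ is given by
\[A\varphi(g)=\int_N\varphi(xg)\,dx.\]
The integral converges absolutely for $\mathrm{Re}(s)$ large and has meromorphic continuation \cite[\S2.4]{Li12}.

\begin{defn}\label{defn-C}
The local coefficient matrix is the endomorphism $\CC(\sigma_{\chi_s})$ of $\Wh(\sigma)$ defined by
\[\Lambda_\lambda\circ A=\ov\Lambda_{\CC(\sigma_{\chi_s})\lambda}\]
for $\mathrm{Re}(s)$ large, and by meromorphic continuation for other $s$.
\end{defn}

\begin{remark}
The map $\varphi\mapsto\varphi(\wt w\,\cdot)$ identifies $\ov I(\sigma)$ with a representation induced from the standard parabolic subgroup $P'$. It turns $A$ into the usual operator attached to $\wt w$. So, up to the choice of Weyl representatives, Definition \ref{defn-C} agrees with \cite{GSS23}.
\end{remark}

\subsection{Compact subgroups}

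\begin{lem}\label{lem-K}
There is a lattice $L\subset\fg$, equal to the sum of its intersections with $\ft$ and the root spaces, such that $\langle H,L\rangle\subset p^2\CO$ and the following hold for all $\ell\geq0$.
\begin{enumerate}
\item $K_\ell=\Exp(\varpi^\ell L)$ and $M_\ell=\Exp(\varpi^\ell L\cap\fm)$ are compact open subgroups of $\wt G$ and $\wt M$. They factor as products of subgroups:
\[K_\ell=\Exp(\varpi^\ell L\cap\ov\fn)\,M_\ell\,\Exp(\varpi^\ell L\cap\fn),\qquad
M_\ell=\Exp(\varpi^\ell L\cap\fu_M)\,\Exp(\varpi^\ell L\cap\ov\fb_M).\]
\item For $Y\in\CO f+\CO H$, the formula $\theta_{\ell,Y}(\Exp Z)=\psi_F(\varpi^{-2\ell}\langle Y,Z\rangle)$ defines a character of $K_\ell$.
\end{enumerate}
\end{lem}
\begin{proof}
Start from any lattice $L^0$ compatible with the root decomposition, and take $L=\varpi^iL^0$ with $i$ large. The groups then lie in the image of a splitting, and (1) is the usual Iwahori factorization. By the Campbell--Hausdorff formula there is a constant $i_0$ such that
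\[\log(\exp Z\exp Z')\equiv Z+Z'\pmod{\varpi^{2\ell+2i-i_0}L^0},\qquad Z,Z'\in\varpi^\ell L.\]
For $i$ large, $\psi_F$ is trivial on $\langle\CO f+\CO H,\varpi^{2i-i_0}L^0\rangle$. This gives (2).
\end{proof}

\begin{defn}\label{defn-level}
We say that $(\sigma,V)$ has level $r$ if
\begin{enumerate}
\item every nonzero subrepresentation contains a nonzero $M_r$-fixed vector;
\item no nonzero element of $\Wh(\sigma)$ vanishes on $V^{M_r}$.
\end{enumerate}
\end{defn}

Since $\Wh(\sigma)$ is finite-dimensional, a representation of finite length has level $r$ for all large $r$.

Let $\CU=\CO^\times\cup\varpi\CO^\times$. This is a compact subset of $F^\times$. From now on we write a parameter of $\chi$ as
\begin{equation}\label{eq-ell}
b=\varpi^{-2\ell}u,\qquad u\in\CU,
\end{equation}
and we put $d_\ell=d(\varpi^{-\ell})$. The conductor of $\chi$ is large exactly when $\ell$ is large.

\section{The central element}\label{sec-central}

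In this section we construct $\wt z_b$ and describe the Bruhat coordinates of nearby points. No representation is involved.

\subsection{The construction}

For $b\in F^\times$, put $Y_b=f+bH$.

\begin{prop}\label{prop-z}
Let $b\in F^\times$.
\begin{enumerate}
\item There is a unique $x_b\in N'$ such that
\[\{g\in G:\Ad(g)Y_b\in bH+\CN_M+\fn\}=Pwx_b.\]
\item We have $\wt wx_b\in U\wt z_b\ov U$ for a unique $\wt z_b\in\wt T$. Its image $z_b$ in $T$ belongs to $Z_M$.
\item The elements $x_b$ and $\wt z_b$ depend continuously on $b$. If $s\in F^\times$ and $\wt d$ is a lift of $d(s)$, then
\[x_{s^2b}=\wt d\,x_b\,\wt d^{-1},\qquad \wt z_{s^2b}=(\wt w\wt d\wt w^{-1})\,\wt z_b\,\wt d^{-1}.\]
Moreover $z_b=\zeta(b)^{-1}z_1$.
\end{enumerate}
\end{prop}

We need the following lemma.

\begin{lem}\label{lem-unique}
Let $b\in F^\times$ and $Y\in bH+\CN_M+\ov\fn$. There is a unique $\ov x\in\ov N$ with $\Ad(\ov x)Y=Y_\fm$, and
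\[\{g\in G:\Ad(g)Y\in bH+\CN_M+\fn\}=P\ov x.\]
\end{lem}
\begin{proof}
For $X\in\CN_M$, the operator $\mathrm{ad}(bH+X)$ is invertible on $\fn$ and on $\ov\fn$. Solving successively along the lower central series, we see that the orbit maps $N\to bH+X+\fn$ and $\ov N\to bH+X+\ov\fn$ are bijective. This gives $\ov x$. The set $bH+\CN_M+\fn$ is $P$-stable, so every $g\in P\ov x$ has the stated property.

Conversely, suppose that $g$ has this property. Choose $x\in N$ with $\Ad(xg)Y\in bH+\CN_M$. Then $xg\ov x^{-1}$ carries one element with semisimple part $bH$ to another. So it centralizes $H$ and lies in $M$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop-z}]
(1) Lemma \ref{lem-unique} applies to $Y_b$ and gives a coset $P\ov x_b$. Write $\ov x_b\in P\omega y$ with $\omega\in N_G(T)$ and $y\in U$. We have
\[\Ad(y)Y_b\in f+\fb,\qquad \Ad(\omega)\Ad(y)Y_b\in\fp.\]
The element $\Ad(y)Y_b$ has a nonzero component in $\fg_{-\alpha}$ for every simple $\alpha$. Hence $-\omega\alpha$ is a root of $P$, and $\omega\alpha$ is not a root of $N$. By Lemma \ref{lem-open}, $P\ov x_b=Pwx_b$ for a unique $x_b\in N'$.

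(2) Write $wx_b=xm\ov x_b$ with $x\in N$ and $m\in M$. We compute the $\fm$-component of $\Ad(wx_b)Y_b$ in two ways. Since $\Ad(\ov x_b)Y_b=bH+f_\fm$, it equals $bH+\Ad(m)f_\fm$. On the other hand, $\Ad(x_b)Y_b$ lies in $f+\fb$, so its $\fm'$-component lies in $f_{\fm'}+\fb_{M'}$. By \eqref{eq-w}, $\Ad(w)$ maps this set to $f_\fm+\fb_M$. Therefore
\[\Ad(m)f_\fm\in f_\fm+\fb_M.\]
By Kostant \cite[Theorem 1.2]{Kos78}, the nilpotent elements of $f_\fm+\fb_M$ form a single free $U_M$-orbit. This is true over $\ov F$, and hence over $F$ by freeness. So $y^{-1}m$ centralizes $f_\fm$ for some $y\in U_M$. The centralizer of the regular nilpotent element $f_\fm$ in $M$ is the direct product of $Z_M$ and a subgroup of $\ov U_M$. Thus $m\in U_MZ_M\ov U_M$ and $wx_b\in UZ_M\ov U$, which proves (2).

(3) The successive solution in Lemma \ref{lem-unique} shows that $\ov x_b$ is a regular function of $b\in F^\times$. Continuity of $x_b$ and $\wt z_b$ follows. Next, we have
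\begin{equation}\label{eq-scale}
Y_{s^2b}=s^2\Ad(d(s))Y_b.
\end{equation}
Hence $d(s)x_bd(s)^{-1}$ has the property that defines $x_{s^2b}$. This gives the first formula. The second follows from
\[\wt wx_{s^2b}=(\wt w\wt d\wt w^{-1})\,\wt wx_b\,\wt d^{-1}.\]
Finally, $wUw^{-1}=U_M\ov N$ gives $wd(s)w^{-1}d(s)^{-1}=\zeta(s^2)^{-1}$, so $z_{s^2b}=\zeta(s^2)^{-1}z_b$. By uniqueness, $x_b$ and $z_b$ are unchanged under extension of $F$. Working over $F(\sqrt b)$, we obtain $z_b=\zeta(b)^{-1}z_1$.
\end{proof}

\subsection{A neighborhood}

Put $T_r=\Exp(\varpi^rL\cap\ft)$ and $\ov B_r=T_r\,\Exp(\varpi^rL\cap\ov\fu_M)$. Both are contained in $M_r$.

\begin{prop}\label{prop-nbhd}
Let $r\geq0$. There is a compact open subgroup $U_0\subset U$ such that, for all $b$ as in \eqref{eq-ell} with $\ell$ large enough,
\[\wt w\,x_b\,(d_\ell U_0d_\ell^{-1})\subset N\cdot U_M\,\wt z_b\,\ov B_r\cdot\ov N.\]
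\end{prop}
\begin{proof}
The group $T_r$ is open in $\wt T$, and $\CU$ is compact. By Proposition \ref{prop-z}, we can choose $U_0$ and a compact set $\Omega\subset\ov U$ such that
\[\wt wx_uU_0\subset U\,\wt z_u\,T_r\,\Omega,\qquad u\in\CU.\]
Let $\wt d$ lift $d_\ell$. Multiply on the left by $\wt w\wt d\wt w^{-1}$ and on the right by $\wt d^{-1}$. By \eqref{eq-Exp}, $\wt d$ commutes with $T_r$. So Proposition \ref{prop-z}(3) gives
\[\wt wx_b(d_\ell U_0d_\ell^{-1})\subset U\,\wt z_b\,T_r\,(d_\ell\Omega d_\ell^{-1}).\]
Conjugation by $d_\ell$ contracts $\ov U$. Hence $d_\ell\Omega d_\ell^{-1}\subset\Exp(\varpi^rL\cap\ov\fu_M)\ov N$ for large $\ell$.
\end{proof}

\section{The stable formula}

In this section we prove the first part of Theorem \ref{intro-main} and deduce stability.

\subsection{The statement}

\begin{thm}\label{thm-main}
For every $r$ there is an integer $a_0$ with the following property. Let $\sigma$ be a representation of $\wt M$ of finite length and level $r$. Let $\chi$ have conductor at least $a_0$ and parameter $b$. Then $c(\chi)\neq0$ and, for all $s\in\mathbb{C}$,
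\[\CC(\sigma_{\chi_s})\lambda=c(\chi)\,|\nu(z_b)|^s\cdot\lambda\circ\sigma(\wt z_b),\qquad\lambda\in\Wh(\sigma).\]
\end{thm}

\begin{cor}\label{cor-stable}
Let $\sigma,\sigma_1,\sigma_2$ be irreducible generic representations of $\wt M$, and let $\omega_\sigma$ be the central character of $\sigma$. The following hold for $\chi$ sufficiently ramified.
\begin{enumerate}
\item An isomorphism $\Wh(\sigma_1)\cong\Wh(\sigma_2)$ of $\wt Z_M$-modules carries $\CC(\sigma_{1,\chi})$ to $\CC(\sigma_{2,\chi})$.
\item $\CC(\sigma_\chi)^n$ is the scalar $c(\chi)^n\omega_\sigma(\wt z_b^{\,n})$. In particular, $\CC(\sigma_\chi)$ is invertible and diagonalizable.
\item If $\wt Z_M$ is central in $\wt M$, then $\CC(\sigma_\chi)$ is the scalar $c(\chi)\omega_\sigma(\wt z_b)$.
\end{enumerate}
\end{cor}
\begin{proof}
Parts (1) and (3) are immediate from Theorem \ref{thm-main}. The commutator of $\wt z_b$ with any element of $\wt M$ lies in $\mu$. So $\wt z_b^{\,n}$ is central, which gives (2).
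\end{proof}

\subsection{The support of eigenvectors}

Fix $\epsilon\in\{0,1\}$ and put $Y(u)=\epsilon f+uH$ for $u\in\CU$. Let $p(u)\in P\bs G$ be the coset attached to $Y(u)$ by Lemma \ref{lem-unique}. Thus $p(u)=Pwx_u$ if $\epsilon=1$, and $p(u)=P$ if $\epsilon=0$. The case $\epsilon=0$ is needed only in Section \ref{sec-plancherel}.

\begin{prop}\label{prop-support}
Let $r\geq0$, and let $\CV\subset\CU\times P\bs G$ be an open set containing the graph of $p$. The following holds for all large $\ell$. Suppose that $\sigma$ has level $r$, that $\chi$ has parameter $\varpi^{-2\ell}u$ with $u\in\CU$, and that $\phi\in I(\sigma_\chi)$ satisfies
\[\phi(gk)=\theta_{\ell,Y(u)}(k)\phi(g),\qquad k\in K_\ell.\]
Then $(u,Pg)\in\CV$ whenever $\phi(g)\neq0$.
\end{prop}
\begin{proof}
Choose a compact set $\Omega\subset\wt G$ that maps onto $P\bs G$. Choose $L_1=\varpi^iL$, $i\geq0$, contained in $\Ad(g)L$ for all $g\in\Omega$. Write $t=\varpi^\ell$. The symbol $\perp$ denotes dual lattices with respect to $\psi_F(\langle\cdot,\cdot\rangle)$. They are taken in $\fm$ for lattices of $\fm$, and in $\ov\fn$ for lattices of $\fn$.

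Suppose that $g\in\Omega$ and $v=\phi(g)\neq0$. Put $Y'=\Ad(g)Y(u)$. By \eqref{eq-Exp},
\begin{equation}\label{eq-eigen}
\phi(\Exp(Z)g)=\psi_F(t^{-2}\langle Y',Z\rangle)\,v,\qquad Z\in tL_1.
\end{equation}
For $Z\in\fn$ the left side is $v$. Hence
\begin{equation}\label{eq-n}
Y'_{\ov\fn}\in t\,(L_1\cap\fn)^\perp.
\end{equation}
For $Z\in tL_1\cap\fm$, we have $\chi(\nu(\exp Z))=\psi_F(t^{-2}\langle uH,Z\rangle)$ by \eqref{eq-b}. So \eqref{eq-eigen} becomes
\[\sigma(\Exp Z)v=\psi_F(t^{-2}\langle X,Z\rangle)\,v,\qquad X=Y'_\fm-uH.\]

Let $e_r$ be the projection of $V$ onto $V^{M_r}$. The subrepresentation generated by $v$ has a nonzero $M_r$-fixed vector. Therefore $e_r\sigma(h)v\neq0$ for some $h\in\wt M$. Let $L_2=\varpi^rL\cap\fm$. If $Z\in tL_1\cap\fm$ and $\Ad(h)Z\in L_2$, then
\[e_r\sigma(h)\sigma(\Exp Z)v=e_r\sigma(h)v,\]
and so $\psi_F(t^{-2}\langle X,Z\rangle)=1$. The dual of an intersection of lattices is the sum of their duals. Thus
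\begin{equation}\label{eq-m}
X\in t\,(L_1\cap\fm)^\perp+t^2\Ad(h^{-1})L_2^\perp.
\end{equation}

Now assume that the proposition fails. We get a sequence of such data with $\ell\to\infty$ and $(u,Pg)\notin\CV$. After passing to a subsequence, $(u,g)$ converges to some $(u_\infty,g_\infty)\in\CU\times\Omega$, and $(u_\infty,Pg_\infty)\notin\CV$. By \eqref{eq-n}, $\Ad(g_\infty)Y(u_\infty)$ lies in $\fp$.

Let $X_\infty$ be the limit of $X$. The first summand in \eqref{eq-m} tends to $0$, so the second tends to $X_\infty$. A homogeneous $M$-invariant polynomial on $\fm$ of degree $j>0$ is $O(|t|^{2j})$ on the second summand, uniformly in $h$. All such polynomials therefore vanish at $X_\infty$, that is, $X_\infty\in\CN_M$. We have shown that
\[\Ad(g_\infty)Y(u_\infty)\in u_\infty H+\CN_M+\fn.\]
Lemma \ref{lem-unique} gives $Pg_\infty=p(u_\infty)$. This contradicts $(u_\infty,Pg_\infty)\notin\CV$.
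\end{proof}

\subsection{The proof}

We now prove Theorem \ref{thm-main}. After increasing $r$, we may assume that $\sigma^0$, viewed as a representation of $\wt M$, has level $r$. Take $U_0$ from Proposition \ref{prop-nbhd}. We require $\ell$ to be so large that
\begin{itemize}
\item $\ell\geq r$ and $\Exp(\varpi^\ell L\cap\fu)\subset U_0$;
\item the conclusion of Proposition \ref{prop-nbhd} holds;
\item the conclusion of Proposition \ref{prop-support} holds for $\epsilon=1$ and
\[\CV=\{(u,Pwx_ux'):u\in\CU,\ x'\in U_0\cap N'\}.\]
\end{itemize}
These conditions depend only on $r$. The characters $\chi$ and $\chi_s$ have the same parameters. We first take $\mathrm{Re}(s)$ large, so that $A$ is given by its integral.

\subsubsection{The test section}
Let $\wt d$ lift $d_\ell$, and put $J=\wt dK_\ell\wt d^{-1}$. Transport $\theta_{\ell,Y_u}$ to a character $\theta$ of $J$. By \eqref{eq-scale},
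\[\theta(\Exp Z)=\psi_F(\langle f+bH,Z\rangle),\qquad Z\in\Ad(d_\ell)\varpi^\ell L.\]
Conjugating Lemma \ref{lem-K}(1), we get factorizations $J=J_{\ov N}J_MJ_N$ and $J_M=J_+J_-$. Here $J_+\subset U_M$, and $J_-$ lies above $\ov B_M$. Since $d_\ell$ contracts $\ov U$ and $\ell\geq r$, we have $J_-\subset M_r$. The groups $J_+$ and $J_N$ lie in $U_\ell:=d_\ell U_0d_\ell^{-1}$.

The character $\theta$ is trivial on $J_{\ov N}$ and equals $\psi$ on $J_N$. On $J_M$ it equals $\theta_0\cdot(\chi\circ\nu)$, where $\theta_0(\Exp Z)=\psi_F(\langle f,Z\rangle)$. The character $\theta_0$ equals $\psi$ on $J_+$ and is trivial on $J_-$.

Let $v_0\in V^{M_r}$. Using Haar measures of total mass one, put
\[v=\int_{J_+}\psi(y)^{-1}\sigma(y)v_0\,dy=\int_{J_M}\theta_0(k)^{-1}\sigma(k)v_0\,dk.\]
Then $\sigma_{\chi_s}(k)v=\theta(k)v$ for $k\in J_M$. So there is a unique $\varphi\in\ov I(\sigma_{\chi_s})$ supported in $\ov PJ_N$ with $\varphi(k)=\theta(k)v$ for $k\in J$. It is a $(J,\theta)$-eigenvector. For every $\lambda\in\Wh(\sigma)$ we have $\lambda(v)=\lambda(v_0)$, and hence
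\begin{equation}\label{eq-left}
\ov\Lambda_\lambda(\varphi)=\Vol(J_N)\,\lambda(v_0).
\end{equation}

\subsubsection{The domain of integration}
The section $A\varphi$ is also a $(J,\theta)$-eigenvector. Apply Proposition \ref{prop-support} to $g\mapsto A\varphi(g\wt d^{-1})$. Since $x_b=d_\ell x_ud_\ell^{-1}$, we find that $A\varphi$ is supported in $Pwx_b(U_\ell\cap N')$. This set lies in the open double coset. Therefore
\begin{equation}\label{eq-right}
\Lambda_\lambda(A\varphi)=\int_\CS\lambda(\varphi(x\wt wx'))\,\psi(x')^{-1}dx\,dx',
\end{equation}
where
\[\CS=\{(x,x')\in N\times x_b(U_\ell\cap N'):\ xwx'\in\ov PJ_N\}.\]
For $(x,x')\in\CS$, write
\[x\wt wx'=h\,\ov x\,k,\qquad h\in\wt M,\quad\ov x\in\ov N,\quad k\in J_N.\]
This decomposition is unique. For $y\in J_+$ it gives
\[\wt w\,x'k^{-1}y=x^{-1}\cdot hy\cdot(y^{-1}\ov xy)\in N\wt M\ov N.\]
The element $x'k^{-1}y$ lies in $x_bU_\ell$. Comparing $\wt M$-components with Proposition \ref{prop-nbhd}, we get
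\begin{equation}\label{eq-h}
hy\in y'\,\wt z_b\,\ov B_r
\end{equation}
for a unique $y'\in U_M$, which depends continuously on $(x,x',y)$.

By the same proposition, $wx'k^{-1}\in NM\ov N$ for all $(x',k)\in x_b(U_\ell\cap N')\times J_N$. For $(x,x')\in\CS$, the $N$-component of this element is $x^{-1}$. So $\CS$ is a continuous image of a compact set, and it is compact.

\subsubsection{The common integral}
The vector $v_0$ is fixed by $\ov B_r$. By \eqref{eq-h},
\[\lambda(\sigma(h)v)=\int_{J_+}\psi(y)^{-1}\lambda(\sigma(hy)v_0)\,dy
=\lambda(\sigma(\wt z_b)v_0)\int_{J_+}\psi(y'y^{-1})\,dy.\]
Also $|\nu(h)|=|\nu(z_b)|$. Hence \eqref{eq-right} becomes
\[\Lambda_\lambda(A\varphi)=\Vol(J_N)\,\kappa\,|\nu(z_b)|^s\,\lambda(\sigma(\wt z_b)v_0),\]
where, with $\delta_P$ the modulus character of $P$,
\[\kappa=\frac1{\Vol(J_N)}\int_\CS\int_{J_+}\delta_P^{-1/2}(h)\,\chi(\nu(h))\,\psi(k)\,\psi(x')^{-1}\,\psi(y'y^{-1})\,dy\,dx\,dx'.\]
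The number $\kappa$ does not depend on $\sigma$, $\lambda$, $v_0$ or $s$.

Apply \eqref{eq-left} to $\CC(\sigma_{\chi_s})\lambda$. We see that the two Whittaker functionals
\[\CC(\sigma_{\chi_s})\lambda\qquad\text{and}\qquad\kappa\,|\nu(z_b)|^s\,\lambda\circ\sigma(\wt z_b)\]
agree on $V^{M_r}$. By Definition \ref{defn-level}(2), they are equal. The second is entire in $s$, so the equality extends to all $s$.

It remains to take $\sigma=\sigma^0$. Its Whittaker space is a line on which $\wt Z_M$ acts trivially. Its local coefficient for $\wt G$ is the same as for $G$. Thus $c(\chi_s)=\kappa|\nu(z_b)|^s$, and in particular $\kappa=c(\chi)$. The function $c(\chi_s)$ is not identically zero, since for a principal series $A$ is a product of rank-one operators that are invertible for generic $s$. Hence $\kappa\neq0$. This proves Theorem \ref{thm-main}. \qed

\section{Split groups}

In this section we compute $c(\chi)$ and $z_b$ for split groups. We then show that the central character does not determine the stable local coefficient of a cover.

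\subsection{The explicit formula}\label{sec-explicit}

Let $G$ be split and pinned, and let $\psi$ restrict to $\psi_F$ on each simple root subgroup. For a simple root $\alpha$, let $\dot s_\alpha$ be the image of $\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$ under the associated homomorphism $\SL_2\to G$. Take $w=\dot s_{\alpha_1}\cdots\dot s_{\alpha_m}$ for a reduced expression. Give each root subgroup the self-dual measure through a Chevalley basis, and use product measures on unipotent groups.

\begin{prop}\label{prop-split}
With products over the roots $\beta$ of $N$, we have
\[c(\chi)=\prod_\beta\gamma(1,\chi^{k_\beta},\psi_F),\qquad z_b=\prod_\beta\beta^\vee(k_\beta b)^{-1}.\]
\end{prop}
\begin{proof}
Both assertions concern the linear group. Let $\eta$ be a character of $T$ and $\sigma=\Ind_{\ov B_M}^M\eta$. Shahidi's multiplicativity \cite[\S3]{Sha81} gives
\begin{equation}\label{eq-mult}
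\CC(\sigma_\chi)=\prod_\beta\gamma\bigl(1,(\eta\circ\beta^\vee)\chi^{k_\beta},\psi_F\bigr).
\end{equation}
To check the normalization, put $w_i=\dot s_{\alpha_1}\cdots\dot s_{\alpha_i}$. Equip the principal series induced from $w_i\ov Bw_i^{-1}$ with the Jacquet functional $\varphi\mapsto\int_U\varphi(w_iy)\psi(y)^{-1}dy$. For $i=0$ and $i=m$ these are $\ov\Lambda_\lambda$ and $\Lambda_\lambda$, where $\lambda$ is the Jacquet functional of $\sigma$. The operator $A$ is the composite of the integrations over the root subgroups of $\beta_i=w_{i-1}\alpha_i$, and the $\beta_i$ are the roots of $N$. After translation by $w_{i-1}$, the $i$th step is Example \ref{ex-SL2} for the character $(\eta\circ\beta_i^\vee)\chi^{k_{\beta_i}}$.

Taking $\eta=1$ gives the formula for $c(\chi)$. Next, $\chi^k$ has parameter $kb$. So for a fixed character $\xi$ and sufficiently ramified $\chi$, Example \ref{ex-SL2} gives
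\[\gamma(1,\xi\chi^k,\psi_F)=\xi(kb)^{-1}\gamma(1,\chi^k,\psi_F).\]
Compare \eqref{eq-mult} with Theorem \ref{thm-main}. We get $\eta(z_b)=\prod_\beta\eta(\beta^\vee(k_\beta b))^{-1}$ for some $b$. Since $z_b=\zeta(b)^{-1}z_1$, the identity does not depend on $b$. It holds for every $\eta$, and the formula for $z_b$ follows.
\end{proof}

\subsection{The double cover of $\SL_3$}

Let $\wt G$ be the nontrivial double cover of $\SL_3$. Identify $\GL_2$ with a Levi subgroup $M$ by $g\mapsto\diag(g,\det g^{-1})$, and let $\nu(g)=\det g$. Suppose that $\psi_F$ has conductor $\CO$. Denote by $a(\chi)$ the conductor exponent of $\chi$.

\begin{prop}\label{prop-counter}
There are irreducible genuine representations $\sigma_1,\sigma_2$ of $\wt M$ with the same central character and with $\dim\Wh(\sigma_i)=1$, such that
\[\CC(\sigma_{2,\chi})=(-1)^{a(\chi)}\,\CC(\sigma_{1,\chi})\neq0\]
for all sufficiently ramified $\chi$.
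\end{prop}
\begin{proof}
We use the distinguished representations of Gelbart--Piatetski-Shapiro \cite{GPS80}. Let $(\cdot,\cdot)$ be the quadratic Hilbert symbol. Lifts of $\diag(a_i)$ and $\diag(b_i)$ have commutator $\prod_i(a_i,b_i)$ \cite[\S0]{KP84}. So a lift of the scalar matrix $a\in\GL_2$ and a lift of $g\in\GL_2$ have commutator $(a,\det g)$. It follows that the center of $\wt M$ is the preimage of the square scalars. It also follows that $\wt Z_M$ is central in $\wt M^+=\wt Z_M\wt{\SL}_2$, the subgroup where the determinant is a square.

Let $\Theta$ be the even Weil representation of $\wt{\SL}_2$. It acts on the even Schwartz functions of $y\in F$, with $u(x)$ acting as multiplication by $\psi_F(xy^2)$. For $a\in F^\times$, its space of Whittaker functionals for $x\mapsto\psi_F(ax)$ is a line if $a$ is a square, and is zero otherwise.

Let $\xi$ be a character of $\wt Z_M$ that extends the central character of $\Theta$. Put
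\[\sigma_\xi=\Ind_{\wt M^+}^{\wt M}(\xi\cdot\Theta).\]
Its restriction to $\wt M^+$ is the sum of the conjugates of $\xi\cdot\Theta$ by $\diag(a,1)$, for $a\in F^\times/F^{\times2}$. The group $\wt Z_M$ acts on them by the distinct characters $\xi\cdot(\,\cdot\,,a)$. Hence $\sigma_\xi$ is irreducible. Only the summand with $a=1$ is $\psi$-generic. So $\Wh(\sigma_\xi)$ is a line, and $\lambda\circ\sigma_\xi(z)=\xi(z)\lambda$ for $z\in\wt Z_M$.

Let $\eta$ be the unramified quadratic character of $Z_M\cong F^\times$. Since $\eta(-1)=1$, we may take $\sigma_1=\sigma_\xi$ and $\sigma_2=\sigma_{\xi\eta}$. These have the same central character. By Proposition \ref{prop-split}, $z_b$ is the scalar matrix $b^{-1}\in\GL_2$. Theorem \ref{thm-main} gives
\[\CC(\sigma_{2,\chi})=\eta(b)\,\CC(\sigma_{1,\chi})\neq0.\]
Finally, $b$ has valuation $-a(\chi)$ when $a(\chi)$ is large.
\end{proof}

\section{Plancherel measures}\label{sec-plancherel}

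In this section $G$ is again quasi-split, and we apply Proposition \ref{prop-support} with $\epsilon=0$. Let $\ov A\colon I(\sigma_{\chi_s})\to\ov I(\sigma_{\chi_s})$ be the intertwining operator defined by integration over $\ov N$. For irreducible $\sigma$, the composite $\ov AA$ is a scalar $j(\sigma_{\chi_s})$, meromorphic in $s$ \cite[\S2.4]{Li12}.

\begin{thm}\label{thm-plancherel}
Let $\sigma$ be an irreducible smooth representation of $\wt M$. If $\chi$ is sufficiently ramified, then
\[j(\sigma_{\chi_s})=j(\chi_s\circ\nu),\]
where the right side is computed for the linear group $G$. Both sides are independent of $s$.
\end{thm}
\begin{proof}
Let $\sigma$ have level $r$. The set $NM_r\ov N$ is an open neighborhood of the identity in $\wt G$. Choose a compact open subgroup $\ov N_0\subset\ov N$ such that $\ov N_0K_\ell\subset NM_r\ov N$ for all large $\ell$.

Let $\chi$ have parameter $\varpi^{-2\ell}u$ with $\ell\geq r$ large. The character $\theta=\theta_{\ell,uH}$ of $K_\ell$ equals $\chi\circ\nu$ on $M_\ell$ and is trivial on the two unipotent factors. Take a nonzero $v_0\in V^{M_r}$. Let $\varphi\in\ov I(\sigma_{\chi_s})$ be the section supported in $\ov PK_\ell$ with $\varphi(k)=\theta(k)v_0$ for $k\in K_\ell$.

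Take $\mathrm{Re}(s)$ large and away from the poles of $\ov A$. By Proposition \ref{prop-support}, $A\varphi$ is supported in $P\ov N_0$. For a section supported in $P\ov N$, the value of its image under $\ov A$ at the identity is given by the defining integral, by analytic continuation. Thus
\[j(\sigma_{\chi_s})v_0=\int_{\ov N_0}\int_N\varphi(x\ov x)\,dx\,d\ov x.\]
The integrand vanishes unless $x\ov x=h\ov x'k$ with $h\in\wt M$, $\ov x'\in\ov N$ and $k\in N\cap K_\ell$. In that case $\ov xk^{-1}=x^{-1}h\ov x'$. Hence $h\in M_r$, the pair $(x,\ov x)$ ranges over a compact set, and $\varphi(x\ov x)=\chi(\nu(h))v_0$.

So $j(\sigma_{\chi_s})$ is the integral of $\chi(\nu(h))$ over a compact set that depends neither on $\sigma$ nor on $s$. The trivial representation of $\wt M$ also has level $r$. It gives the same integral, and the theorem follows.
\end{proof}

\begin{thebibliography}{GHPS79}
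\bibitem[Ban98]{Ban98} W. D. Banks, {\it Heredity of Whittaker models on the metaplectic group.} Pacific J. Math. 185 (1998), 89--96.
\bibitem[Bar95]{Bar95} E. M. Baruch, {\it Local factors attached to representations of $p$-adic groups and strong multiplicity one.} Ph.D. thesis, Yale University, 1995.
\bibitem[BD01]{BD01} J.-L. Brylinski and P. Deligne, {\it Central extensions of reductive groups by $K_2$.} Publ. Math. IH\'ES 94 (2001), 5--85.
\bibitem[CS80]{CS80} W. Casselman and J. Shalika, {\it The unramified principal series of $p$-adic groups II. The Whittaker function.} Compositio Math. 41 (1980), 207--231.
\bibitem[CPSS08]{CPSS08} J. W. Cogdell, I. I. Piatetski-Shapiro and F. Shahidi, {\it Stability of $\gamma$-factors for quasi-split groups.} J. Inst. Math. Jussieu 7 (2008), 27--66.
\bibitem[CST17]{CST17} J. W. Cogdell, F. Shahidi and T.-L. Tsai, {\it Local Langlands correspondence for $\GL_n$ and the exterior and symmetric square $\varepsilon$-factors.} Duke Math. J. 166 (2017), 2053--2132.
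\bibitem[Del73]{Del73} P. Deligne, {\it Les constantes des \'equations fonctionnelles des fonctions $L$.} Lecture Notes in Math. 349, Springer, 1973, 501--597.
\bibitem[DS26]{DS26} T. Deng and D. She, {\it Stability of the exterior cube $\gamma$-factors for $\GL(6)$.} arXiv:2606.28091.
\bibitem[GL18]{GL18} W. T. Gan and L. Lomel\'i, {\it Globalization of supercuspidal representations over function fields and applications.} J. Eur. Math. Soc. 20 (2018), 2813--2858.
\bibitem[Gao18]{Gao18} F. Gao, {\it The Langlands--Shahidi $L$-functions for Brylinski--Deligne extensions.} Amer. J. Math. 140 (2018), 83--137.
\bibitem[GSS21]{GSS21} F. Gao, F. Shahidi and D. Szpruch, {\it Restrictions, $L$-parameters, and local coefficients for genuine representations.} arXiv:2102.08859.
\bibitem[GSS23]{GSS23} F. Gao, F. Shahidi and D. Szpruch, {\it Local coefficients and gamma factors for principal series of covering groups.} Mem. Amer. Math. Soc. 283 (2023). arXiv:1902.02686.
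\bibitem[GHPS79]{GHPS79} S. Gelbart, R. Howe and I. I. Piatetski-Shapiro, {\it Uniqueness and existence of Whittaker models for the metaplectic group.} Israel J. Math. 34 (1979), 21--37.
\bibitem[GPS80]{GPS80} S. Gelbart and I. I. Piatetski-Shapiro, {\it Distinguished representations and modular forms of half-integral weight.} Invent. Math. 59 (1980), 145--188.
\bibitem[How74]{How74} R. Howe, {\it The Fourier transform and germs of characters (case of $\GL_n$ over a $p$-adic field).} Math. Ann. 208 (1974), 305--322.
\bibitem[JS85]{JS85} H. Jacquet and J. Shalika, {\it A lemma on highly ramified $\varepsilon$-factors.} Math. Ann. 271 (1985), 319--332.
\bibitem[JK21]{JK21} Y. Jo and M. Krishnamurthy, {\it The Langlands--Shahidi method for pairs via types and covers.} arXiv:2104.04876.
\bibitem[KP84]{KP84} D. A. Kazhdan and S. J. Patterson, {\it Metaplectic forms.} Publ. Math. IH\'ES 59 (1984), 35--142.
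\bibitem[Kos78]{Kos78} B. Kostant, {\it On Whittaker vectors and representation theory.} Invent. Math. 48 (1978), 101--184.
\bibitem[Li12]{Li12} W.-W. Li, {\it La formule des traces pour les rev\^etements de groupes r\'eductifs connexes. II. Analyse harmonique locale.} Ann. Sci. \'Ec. Norm. Sup\'er. 45 (2012), 787--859.
\bibitem[MW87]{MW87} C. M\oe glin and J.-L. Waldspurger, {\it Mod\`eles de Whittaker d\'eg\'en\'er\'es pour des groupes $p$-adiques.} Math. Z. 196 (1987), 427--452.
\bibitem[MW95]{MW95} C. M\oe glin and J.-L. Waldspurger, {\it Spectral decomposition and Eisenstein series.} Cambridge Tracts in Math. 113, 1995.
\bibitem[NV21]{NV21} P. D. Nelson and A. Venkatesh, {\it The orbit method and analysis of automorphic forms.} Acta Math. 226 (2021), 1--209.
\bibitem[Pat15]{Pat15} S. Prakash Patel, {\it A theorem of M\oe glin and Waldspurger for covering groups.} Pacific J. Math. 273 (2015), 225--239.
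\bibitem[Rod75]{Rod75} F. Rodier, {\it Mod\`ele de Whittaker et caract\`eres de repr\'esentations.} Lecture Notes in Math. 466, Springer, 1975, 151--171.
\bibitem[Sha81]{Sha81} F. Shahidi, {\it On certain $L$-functions.} Amer. J. Math. 103 (1981), 297--355.
\bibitem[Sha90]{Sha90} F. Shahidi, {\it A proof of Langlands' conjecture on Plancherel measures; complementary series for $p$-adic groups.} Ann. of Math. 132 (1990), 273--330.
\bibitem[Sha02]{Sha02} F. Shahidi, {\it Local coefficients as Mellin transforms of Bessel functions: towards a general stability.} Int. Math. Res. Not. (2002), no. 39, 2075--2119.
\bibitem[Spr98]{Spr98} T. A. Springer, {\it Linear algebraic groups.} 2nd ed., Birkh\"auser, 1998.
\bibitem[Szp19]{Szp19} D. Szpruch, {\it On Shahidi local coefficients matrix.} Manuscripta Math. 159 (2019). arXiv:1609.08122.
\bibitem[Zha17]{Zha17} Q. Zhang, {\it Stability of Rankin--Selberg gamma factors for $\Sp(2n)$, $\wt{\Sp}(2n)$ and $\mathrm{U}(n,n)$.} Int. J. Number Theory 13 (2017).
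\end{thebibliography}

\end{document}
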